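\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\LB}{\mathcal{B}}
\newcommand{\LC}{\mathcal{C}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\LT}{\mathcal{T}}
\newcommand{\LY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\QD}{\mathrm{QD}}

\title{The Backbone Three-Point Function for Critical Planar\\ Percolation and the FK-Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

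\begin{abstract}
The backbone of a critical cluster is made of the points with two disjoint arms of the same color. Nolin, Qian, Sun and Zhuang found its exponent, which is transcendental. We determine its three-point function. For every $\kappa\in(4,8)$ we compute the joint moments of the conformal radii of three faces of a two-connected component of $\CLE_\kappa$. We deduce that the normalized probability that $n$ lattice points share a backbone has a M\"obius covariant scaling limit, and we give the limit exactly for $n=3$. This is the backbone counterpart of the Delfino--Viti formula. The constant is the imaginary DOZZ constant times a new explicit factor. It is about $1.277$ for percolation and $1.219$ for the FK-Ising model.
\end{abstract}

\section{Introduction}

Fix $q\in[1,4)$ and let $\phi$ be the critical random-cluster measure on $\delta\Z^2$ with cluster weight $q$. The case $q=2$ is the FK-Ising model. The interfaces between primal and dual clusters form a family of loops. The corresponding continuum object is the conformal loop ensemble $\CLE_\kappa$ with
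\[\kappa=4\pi/\arccos(-\sqrt q/2).\]
We also consider critical site percolation on the triangular lattice, for which $\kappa=6$. Our lattice theorem uses the following input.
\begin{itemize}
\item[(C)] As $\delta\to0$, the loops can be coupled with whole-plane nested $\CLE_\kappa$ so that macroscopic loops are matched one to one and converge uniformly.
\end{itemize}
This holds for site percolation \cite{CN} and for the FK-Ising model \cite{KS}; one passes from bounded domains to the plane by mixing. It is stated for all $q\in[1,4]$ in the recent preprint \cite{OAI}.

An arm is a primal or dual path across an annulus. When both colors occur, the arms come with interfaces, and SLE computations give the exponents for percolation \cite{SW} and several families of exponents for the FK-Ising model \cite{Wu}. Disjoint arms of a single color come with no interface. Their exponents are different \cite{BN} and were left open in \cite{Wu}. The two-arm case, called the backbone exponent, was solved in \cite{NQSZ}. To state the answer, set
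\[\beta=\frac4\kappa,\qquad \theta_0=\frac1\beta-1,\qquad \lambda(\theta)=\frac\beta2(\theta_0^2-\theta^2),\qquad F(\theta)=\sin(2\pi\beta\theta)-\theta\sin(2\pi\beta).\]
The function $F(\theta)/\sin(\pi\theta)$ has a unique zero $\theta_*$ in $(\theta_0,1/\beta)$, and the backbone exponent is $\xi=-\lambda(\theta_*)$. It equals $0.35666\ldots$ for $\kappa=6$ and $0.26786\ldots$ for $\kappa=16/3$.

These numbers lie outside the Kac table, which raises the question of what conformal field stands behind them. After the exponent, the basic invariant of such a field is its three-point constant. For one arm, this constant governs the probability that three points share a cluster. Delfino and Viti \cite{DV} predicted its value, and Ang, Cai, Sun and Wu \cite{ACSW1} proved the prediction. For the backbone the constant has been simulated \cite{LDJS}, but to our knowledge no formula has been proposed. In this paper we derive one.

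We need two special functions. Let $Y$ be the even entire function with
\[\log Y(x)=\int_0^\infty\Big(\frac{\beta x^2}{4}e^{-\tau}-\frac{\sinh^2(x\tau/2)}{\sinh\tau\,\sinh(\tau/\beta)}\Big)\frac{d\tau}\tau,\qquad |x|<1+1/\beta.\]
It is Zamolodchikov's $\Upsilon$, up to an affine change of variable and a Gaussian factor. Its zeros are $\pm(1+1/\beta+2j+2j'/\beta)$ for integers $j,j'\ge0$. For $\boldsymbol\theta=(\theta_1,\theta_2,\theta_3)$, put
\[\LY(\boldsymbol\theta)=Y(\theta_1+\theta_2+\theta_3)\,Y(\theta_1+\theta_2-\theta_3)\,Y(\theta_1-\theta_2+\theta_3)\,Y(-\theta_1+\theta_2+\theta_3).\]
The second function is
\begin{equation}\label{eqn::B}
\LB(\boldsymbol\theta)=\frac{\pi\beta}{\sin\pi\beta}\prod_{i=1}^3\sin(\pi\beta\theta_i)+\sin(2\pi\beta)\,J-\sum_{i=1}^3\sin(2\pi\beta\theta_i)\,J_i,
\end{equation}
where
\[J=\int_0^\infty\frac{\cosh\tau\prod_{j}\sinh(\theta_j\tau)}{\sinh^2\tau\,\sinh(\tau/\beta)}\,d\tau,\qquad
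J_i=\int_0^\infty\frac{\cosh(\theta_i\tau)\prod_{j\ne i}\sinh(\theta_j\tau)}{\sinh\tau\,\sinh(\tau/\beta)}\,d\tau.\]
The integrals converge when $\sum|\theta_i|<1+1/\beta$. Expanding the integrands in exponentials continues them meromorphically, with simple poles at zeros of the factors of $\LY$. So $\LY\LB$ is entire.

A \emph{block} of a lattice configuration is a maximal $2$-connected subgraph of the open graph. Its \emph{faces} are the components of its complement. Section~\ref{sec::pre} gives the same notions for CLE. For distinct points $z_1,z_2,z_3$, let $\LE$ be the event that they lie in three different faces of one block. Let $r_i$ be the conformal radius, seen from $z_i$, of the face containing $z_i$. Let $R_i$ be the conformal radius, seen from $z_i$, of the outermost loop separating $z_i$ from the other two points. The joint moments of the $R_i$ are known explicitly \cite{ACSW1}.

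\begin{theorem}\label{thm::cle}
Fix $\kappa\in(4,8)$. For $\theta_i\in(0,\theta_0]$ and $\lambda_i=\lambda(\theta_i)$, whole-plane $\CLE_\kappa$ satisfies
\begin{equation}\label{eqn::main}
\E\Big[\one_\LE\prod_{i=1}^3r_i^{\lambda_i}\Big]=\frac{\sin\pi\beta}{2\pi\beta}\,\LB(\boldsymbol\theta)\,\E\Big[\prod_{i=1}^3R_i^{\lambda_i}\Big]\prod_{i=1}^3\frac{2\sin(\pi\beta)\sin(\pi\theta_i)\cot(\pi\beta\theta_i)}{\beta\sin(\pi\theta_0)F(\theta_i)}.
\end{equation}
If the points are at mutual distance one, this equals
\begin{equation}\label{eqn::product}
\LY(\boldsymbol\theta)\LB(\boldsymbol\theta)\prod_{i=1}^3\frac{g(\theta_i)}{F(\theta_i)},
\end{equation}
where $g$ is analytic and positive on $(0,1/\beta)$.
\end{theorem}

Let $P_n^\delta(z_1,\ldots,z_n)$ be the probability that the lattice vertices closest to $z_1,\ldots,z_n$ belong to one block.

\begin{theorem}\label{thm::lattice}
Consider critical site percolation on the triangular lattice, the critical FK-Ising model, or any critical random-cluster model with $q\in[1,4)$ satisfying \textup{(C)}. For $n\ge2$ and distinct points, the limit
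\[G_n(z_1,\ldots,z_n)=\lim_{\delta\to0}\frac{P_n^\delta(z_1,\ldots,z_n)}{P_2^\delta(0,1)^{n/2}}\]
exists in $(0,\infty)$. It satisfies $G_n(\psi(z_1),\ldots,\psi(z_n))=G_n(z_1,\ldots,z_n)\prod_i|\psi'(z_i)|^{-\xi}$ for M\"obius maps $\psi$. Moreover $G_2=|z_1-z_2|^{-2\xi}$ and $G_3=\mathsf C\prod_{i<j}|z_i-z_j|^{-\xi}$, where
\begin{equation}\label{eqn::constant}
\mathsf C^2=2\pi\beta\sin^2(\pi\beta)\,\LY(\theta_0,\theta_0,\theta_0)\lim_{\theta\to\theta_*}\frac{(\LY\LB)(\theta,\theta,\theta)^2}{(\LY\LB)(\theta,\theta,\theta_0)^3}.
\end{equation}
\end{theorem}

\begin{remark}
We show in \eqref{eqn::Bdiag} that $\LB(\theta_*,\theta_*,\theta_0)=-F'(\theta_*)/2$ when $\theta_*\ne1$. So the limit in \eqref{eqn::constant} is a plain evaluation, except at $\kappa=5.593\ldots$, where $\theta_*=1$. For rational $\kappa$ the integrals in \eqref{eqn::B} can be computed by residues. Numerical evaluation gives
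\[\mathsf C\approx1.277\quad(\kappa=6),\qquad \mathsf C\approx1.219\quad(\kappa=16/3).\]
The cluster constants of \cite{DV} are about $1.022$ and $1.052$. The simulations of \cite{LDJS} also found the backbone constant to be the larger one.
\end{remark}

\begin{remark}
Taking $\theta_i=\theta_0$ in \eqref{eqn::main} gives
\begin{equation}\label{eqn::probE}
\PP[\LE]=\frac{\LB(\theta_0,\theta_0,\theta_0)}{2\pi\beta\sin^2(\pi\beta)}.
\end{equation}
This is $\frac13-\frac{\sqrt3}{4\pi}$ for percolation and $\frac8{9\sqrt3}-\frac2{3\pi}$ for the FK-Ising model.
\end{remark}

\begin{remark}
The function $F$ also vanishes at $\theta=1$, which corresponds to the polychromatic two-arm exponent $1-\kappa/8$. For $\theta_1=1$ one has $J=J_1$, while $J_2=\frac{\pi\beta}2\sin(\pi\beta\theta_3)/(\cos\pi\beta\theta_2+\cos\pi\beta\theta_3)$ and symmetrically for $J_3$. Hence $\LB(1,\theta_2,\theta_3)=0$ identically, which cancels the spurious pole in \eqref{eqn::product}. The proof does not use this cancellation, so it is an independent check of \eqref{eqn::B}.
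\end{remark}

\noindent\textbf{Relation to previous works.}
As in \cite{SW,Wu}, we first compute in the continuum and then pass to the lattice. Continuum blocks are the thin gaskets of \cite{NQSZ}. The exponent $\xi$ was rederived with SLE martingales in \cite{MW}, and Cai \cite{Cai} gave a spectral characterization of higher monochromatic exponents of percolation. These results concern exponents, not three-point constants.

We use the welding theorems of \cite{AHS2,ACSW2} and the cluster formula of \cite{ACSW1}. The method of dividing a quantum partition function by the DOZZ constant is also from \cite{ACSW1}. The tree of blocks is classical in the enumeration of maps \cite{Tutte}. The coupling in Lemma~\ref{lem::decouple} follows \cite{GPS,Camia}.

The main new step is to recover the block from the cluster. We subtract the configurations in which a single loop splits the three points, and we then remove the chain of smaller blocks leading to each point. The subtracted terms do not factorize over the points. They produce the integrals in \eqref{eqn::B}.

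\medskip
We do not obtain the three-point constant for three or more monochromatic arms, where an obstruction can involve several loops. For $n\ge4$ we prove existence and covariance of $G_n$, but give no formula.

\section{Preliminaries on CLE and quantum surfaces}\label{sec::pre}

\noindent\textbf{Notation.} We write $a\lesssim b$ if $a/b$ is bounded, and $a\asymp b$ if also $b\lesssim a$. We write $B(z,r)$ for a disk and $\U=B(0,1)$. For a simply connected domain $V$ of the Riemann sphere, $\CR(V,z)=|\psi'(0)|$, where $\psi:\U\to V$ is conformal and $\psi(0)=z$. We use three standard identities for the Bessel function $K_\nu$, $\nu>0$:
\begin{gather}
K_\nu(\ell)=\int_0^\infty e^{-\ell\cosh\tau}\cosh(\nu\tau)\,d\tau=\frac\ell\nu\int_0^\infty e^{-\ell\cosh\tau}\sinh\tau\sinh(\nu\tau)\,d\tau,\label{eqn::K1}\\
\int_0^\infty e^{-\ell\cosh\tau}K_\nu(\ell)\,d\ell=\frac{\pi\sinh(\nu\tau)}{\sin(\pi\nu)\sinh\tau}\qquad(\nu<1),\label{eqn::K2}\\
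\int_0^\infty K_\nu(\ell)K_{\nu'}(\ell)\,d\ell=\frac{\pi^2}{2(\cos\pi\nu+\cos\pi\nu')}\qquad(\nu+\nu'<1).\label{eqn::K3}
\end{gather}

\noindent\textbf{Loops, pockets and blocks.} Fix $\kappa\in(4,8)$. Whole-plane nested $\CLE_\kappa$ is locally finite \cite{IG4} and M\"obius invariant \cite{GMQ}. Given a loop chosen from the counting measure, the ensembles in its complementary components are independent nested CLEs. In a simply connected domain $V\ni z$, let $V'$ be the component containing $z$ of the complement of the outermost loop around $z$. By \cite{SSW},
\begin{equation}\label{eqn::ssw}
\E\big[\CR(V',z)^{\lambda(\theta)}\big]=\chi(\theta)\,\CR(V,z)^{\lambda(\theta)},\qquad \chi(\theta)=\frac{-\cos\pi\beta}{\cos(\pi\beta\theta)},\qquad 0<\theta\le\theta_0.
\end{equation}

The winding number splits the complementary components of a loop into two \emph{sides}. We call one side primal and the other dual, consistently across the ensemble. An independent fair coin selects one of the two consistent labelings.

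A \emph{pocket} of a loop is a component on its primal side. Pockets are Jordan domains. Let $U$ be a pocket. Fill each loop inside $U$ by adding all its complementary components except the one containing the exterior of $U$. The \emph{block} of $U$ is what remains of $\overline U$ when the interiors of these filled loops are removed. Each face of this block is the exterior of a pocket with the same block.

Join each loop to the blocks of its pockets, and to the dual cluster on its other side. This defines a tree. Removing a block leaves one branch for each face. Removing a loop leaves one branch for each of its \emph{parts}, meaning each pocket and the whole dual side. Almost surely, a fixed point of the plane determines an end of the tree.

\medskip
\noindent\textbf{Quantum surfaces.} Let $\gamma=2\sqrt\beta$, $Q=2/\gamma+\gamma/2$ and $\mu=\sin\pi\beta$. To $\theta$ we associate the insertion $\alpha=Q-\gamma\theta/2$. Then $\theta_0$ corresponds to $\alpha=\gamma$, and $\lambda(\theta)=\alpha(Q-\alpha/2)-2$. We write $A$ for quantum area and $\ell$ for quantum boundary length.

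Let $\QD$ be the infinite measure on unmarked quantum disks. Let $\QD^\alpha$ be the Liouville disk with a bulk insertion $\alpha$, normalized so that $\QD^\gamma$ is $\QD$ with a point marked according to area. Likewise, the Liouville sphere with three insertions $\gamma$ is, up to a constant, the quantum sphere with three points marked according to area \cite{AHS1,ARS}. The next three lemmas are quoted.

\begin{lemma}[\cite{AG,ARS}]\label{lem::disk}
Under $\QD$ the density of $\ell$ is proportional to $\ell^{-2-1/\beta}$. Under $e^{-\mu A}\QD$ it is proportional to $\ell^{-2}K_{1/\beta}(\ell)$. Under $e^{-\mu A}\QD^\alpha$ it is $k(\theta)\ell^{-1}K_\theta(\ell)$, where $k$ is analytic and positive on $(0,1/\beta)$.
\end{lemma}

\begin{lemma}\label{lem::sphere}
Let $z_1,z_2,z_3$ be at mutual distance one and let $\theta_i\in(0,\theta_0]$. Let $\mathcal Z(\boldsymbol\theta)$ be the integral of $e^{-\mu A}$ for the Liouville sphere with insertions $\alpha_i$ at $z_i$.
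\begin{enumerate}
\item \textup{(DOZZ formula \cite{KRV}.)} We have $\mathcal Z(\boldsymbol\theta)=\prod_ih(\theta_i)/\LY(\boldsymbol\theta)$, with $h$ analytic and positive on $(0,1/\beta)$.
\item \textup{(\cite{ACSW1}.)} We have $\mathcal Z(\boldsymbol\theta)\,\E[\prod_iR_i^{\lambda_i}]=\prod_i\mathcal N(\theta_i)$ for a function $\mathcal N$ of one variable.
\end{enumerate}
\end{lemma}

We next recall generalized quantum disks \cite{MSW}. Take a spectrally positive $1/\beta$-stable process, and decorate each jump with an independent quantum disk whose boundary length is the size of the jump. These disks are called \emph{beads}. We normalize $\QD$ so that their intensity is $\ell\,\QD$. A \emph{rooted generalized disk} is a decorated excursion above the running infimum, under the It\^o measure for which the local time is minus the infimum. Its generalized boundary length $L$ is the duration of the excursion. The \emph{unrooted} measure is obtained by dividing by $L$ and forgetting the root.

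\begin{lemma}[\cite{AHS2,ACSW2}]\label{lem::weld}
Draw an independent $\CLE_\kappa$ on the quantum sphere. The following identities hold up to positive finite constants.
\begin{enumerate}
\item Choose a loop from the counting measure. Its two sides have the law of an unrooted and a rooted generalized disk with the same length $L$, integrated against $dL$.
\item Choose a pocket from the counting measure. The pocket and its exterior have the law of two samples of $\QD$ with the same length $\ell$, integrated against $\ell\,d\ell$.
\end{enumerate}
\end{lemma}

The second item combines the duality of the $\SLE_\kappa$ and $\SLE_{16/\kappa}$ loop measures \cite{ACSW2} with the welding theorem of \cite{AHS2}.

Insertions are changed by the following argument from \cite{AHS1,ARS,ACSW1}. Let $V\ni z_i$ be simply connected, independent of the field $\varphi$, and free of other insertions. Map $\U$ onto $V$ by $\psi$ with $\psi(0)=z_i$. Let $\tilde\varphi_\rho$ be the average of $\varphi\circ\psi+Q\log|\psi'|$ on the circle of radius $\rho<1$.

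\begin{lemma}\label{lem::reweight}
Weight by $\rho^{(\alpha^2-\gamma^2)/2}e^{(\alpha-\gamma)\tilde\varphi_\rho}$ and consider the field outside $\psi(\rho\U)$. On the Liouville sphere, this changes the insertion at $z_i$ from $\gamma$ to $\alpha$ and multiplies the measure by $\CR(V,z_i)^{\lambda(\theta)}$. On a disk, the same weight turns $\QD^\gamma$ into $\QD^\alpha$.
\end{lemma}
\begin{proof}
Let $\bar\varphi$ be the average of $\varphi$ against harmonic measure on $\psi(\rho\,\partial\U)$, and let $r=\CR(V,z_i)$. By Girsanov's theorem, the weight $(\rho r)^{(\alpha^2-\gamma^2)/2}e^{(\alpha-\gamma)\bar\varphi}$ changes the insertion. This applies to the disk as well, with $r=1$. Since $\tilde\varphi_\rho=\bar\varphi+Q\log r$, the stated weight has the additional factor $r^{(\alpha-\gamma)Q-(\alpha^2-\gamma^2)/2}=r^{\lambda(\theta)}$.
\end{proof}

The weighted measures are consistent as $\rho$ decreases, and we always pass to the limit $\rho\to0$. The weight depends only on the marked quantum surface $V$, so it can be applied to both sides of a welding identity.

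\section{Proof of Theorem \ref{thm::cle}}

Both sides of \eqref{eqn::main} have the same M\"obius covariance. We therefore place $z_1,z_2,z_3$ at mutual distance one. Throughout this section $\theta_i\in(0,\theta_0]$. Then $\lambda_i\ge0$, and $\sum\theta_i<1+1/\beta$ because $\beta>1/2$. The radii $r_i$ and $R_i$ are bounded, since their domains omit two fixed points.

\subsection{Definitions and Statements}

Let $\LL_i$ be the outermost loop with $z_i$ on one side and the other two points on the other side. Then $R_i$ is the conformal radius of the component of its complement that contains $z_i$. The loops $\LL_1,\LL_2,\LL_3$ bound a common cluster. Let $\LC$ be the event that this cluster is primal. It has probability $1/2$ and is independent of the unlabeled loops.

The three ends of the tree given by $z_1,z_2,z_3$ meet at a unique vertex. On $\LC^c$ this vertex is a dual cluster. On $\LC$ it is a block or a loop. So $\LC$ is the disjoint union of the following five events:
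\begin{itemize}
\item $\LE$: some block has the three points in three different faces;
\item $\LT$: some loop has the three points in three different pockets;
\item $\LT_j$, $j=1,2,3$: some loop has $z_j$ on its dual side and the other two points in two different pockets.
\end{itemize}
In each case the block or loop is unique. On $\LT$ and $\LT_j$, let $\rho_i$ be the conformal radius, seen from $z_i$, of the complementary component of that loop containing $z_i$.

Let $c_0$ be the constant in Lemma~\ref{lem::weld}(1) when the sphere with three marked points is normalized as a Liouville sphere. For a function $X$ of the CLE, write
\[\langle X\rangle=c_0^{-1}\mathcal Z(\boldsymbol\theta)\,\E[X].\]
Also put $p(\theta)=\pi k(\theta)/\sin(\pi\theta)$ and $p_i=p(\theta_i)$ for $0\le i\le3$.

\begin{proposition}\label{prop::vertices}
We have
\begin{align}
\Big\langle\one_{\LT}\prod\rho_i^{\lambda_i}\Big\rangle&=\frac{\beta\sin\pi\beta}{\pi}\,p_1p_2p_3\,J,\label{eqn::T}\\
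\Big\langle\one_{\LT_j}\prod\rho_i^{\lambda_i}\Big\rangle&=\frac{\beta\sin(\pi\beta\theta_j)}{\pi}\,p_1p_2p_3\,J_j,\label{eqn::Tj}\\
\Big\langle\one_{\LC}\prod R_i^{\lambda_i}\Big\rangle&=\frac{\beta^2\cos^2\pi\beta}{2\sin\pi\beta}\prod_{i=1}^3p_i\tan(\pi\beta\theta_i).\label{eqn::C}
\end{align}
\end{proposition}

\begin{proposition}\label{prop::legs}
We have
\[\E\Big[\one_\LE\prod R_i^{\lambda_i}\Big]=\E\Big[\one_\LE\prod r_i^{\lambda_i}\Big]\prod a(\theta_i),\qquad a(\theta)=\frac{\beta\sin(\pi\theta_0)F(\theta)}{2\sin(\pi\beta)\sin(\pi\theta)\cos(\pi\beta\theta)}.\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm::cle}]
On $\LT$ or $\LT_j$, suppose that $z_i$ lies in a pocket of the central loop. Then $\LL_i$ is the outermost loop around $z_i$ in that pocket, and \eqref{eqn::ssw} applies. If instead $z_i$ lies on the dual side, then $\LL_i$ is the central loop and $R_i=\rho_i$. Write $\chi_i=\chi(\theta_i)$. The partition of $\LC$ and Proposition~\ref{prop::legs} give
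\[\Big\langle\one_\LE\prod r_i^{\lambda_i}\Big\rangle\prod\frac{a(\theta_i)}{\chi_i}
=\frac{\langle\one_\LC\prod R_i^{\lambda_i}\rangle}{\chi_1\chi_2\chi_3}-\Big\langle\one_\LT\prod\rho_i^{\lambda_i}\Big\rangle-\sum_j\frac{\langle\one_{\LT_j}\prod\rho_i^{\lambda_i}\rangle}{\chi_j}.\]
By Proposition~\ref{prop::vertices}, the three terms on the right are the three terms of \eqref{eqn::B}, each multiplied by $\beta p_1p_2p_3/(-2\pi\cos\pi\beta)$.

Dividing by the first term on the right and using $\E[\one_\LC\prod R_i^{\lambda_i}]=\frac12\E[\prod R_i^{\lambda_i}]$ gives \eqref{eqn::main}. Next, $p(\theta)\chi(\theta)/a(\theta)$ is a positive constant times $k(\theta)/F(\theta)$. So dividing by $\mathcal Z$ instead gives \eqref{eqn::product}, with $g$ proportional to $k/h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop::vertices}}

We first count generalized disks with several marked beads. Unless stated otherwise, all surfaces carry the weight $e^{-\mu A}$. For $\tau\ge0$ put
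\[s=\cosh(\tau/\beta),\qquad\Phi(s)=\cosh\tau,\qquad\text{so that}\qquad\Phi'(s)=\frac{\beta\sinh\tau}{\sinh(\tau/\beta)}.\]

\begin{lemma}\label{lem::forest}
The unit of generalized length can be chosen so that the following holds.
\begin{enumerate}
\item For the rooted generalized disk, the density of $L$ is $\frac{\beta\sin\pi\beta}{\pi}L^{-1}K_\beta(L)$.
\item Mark $m$ distinct beads and weight the $i$th by a nonnegative function of that bead. Let $w_i(\ell)$ be the length density of the correspondingly weighted bead intensity, and let $u_i(s)=\int e^{-\Phi(s)\ell}w_i(\ell)\,d\ell$. Then the integral of $e^{-sL}$ for the rooted measure is
\[(-\partial_s)^{m-1}\big[\Phi'u_1\cdots u_m\big].\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a weight $G$ on beads with $0\le G\le1$, put
\[\Psi_G(x)=\int\big(e^{-x\ell}G-1+x\ell\big)\,\ell\,d\QD.\]
Let $\mathbf n$ be the unweighted It\^o measure. Stopping the exponential martingale of the decorated process when it first reaches $-1$ shows that
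\[\Phi_G(s)=\mathbf n\Big[1-e^{-sL}\prod_{\text{beads}}G\Big]\]
is the largest root of $\Psi_G(x)=s$.

Take first $G=e^{-\mu A}$ and write $\Psi=\Psi_G$. By Lemma~\ref{lem::disk}, $\Psi''(x)$ is proportional to $\int e^{-x\ell}\ell K_{1/\beta}(\ell)\,d\ell$. Differentiate \eqref{eqn::K2} in $x=\cosh\tau$ and continue it to $\nu=1/\beta<2$. This shows that $\Psi''$ is proportional to $\partial_x^2\cosh(\tau/\beta)$. The conditional mean of $G$ given $\ell$ is $1+O(\ell^2)$. Hence $\Psi(x)$ is a constant times $x^{1/\beta}$ plus $o(1)$ as $x\to\infty$. The same is true of $\cosh(\tau/\beta)$, so the two functions are proportional.

We choose the unit of $L$ to make them equal. Then $\Phi_G=\Phi$. Item 1 follows because, by \eqref{eqn::K2}, $\Phi'$ is the Laplace transform of $\frac{\beta\sin\pi\beta}\pi K_\beta(L)$.

For item 2, suppose first that the weights $g_i$ are bounded and vanish unless $\ell$ lies in a compact subset of $(0,\infty)$. Take $G=e^{-\mu A}(1-\sum t_ig_i)$ with small $t_i\ge0$. Then
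\[\Psi_G(x)=\Psi(x)-\sum_it_i\int e^{-x\ell}w_i(\ell)\,d\ell.\]
By Lagrange inversion, the coefficient of $t_1\cdots t_m$ in $\Phi_G(s)$ is $\partial_s^{m-1}[\Phi'u_1\cdots u_m]$. By the definition of $\Phi_G$, it is also $(-1)^{m-1}$ times the desired integral. General weights follow by monotone convergence.
\end{proof}

Given their lengths, the beads are independent. So item 2 remains true when a marked bead is replaced by a sample from any measure with length density $w_i$, as in Lemma~\ref{lem::reweight}. Dividing by $L$ amounts to integrating in $s$ up to infinity. The unrooted Laplace transforms for $m=1,2,3$ are therefore
\begin{equation}\label{eqn::Z}
Z_1=\int e^{-\Phi\ell}w_1(\ell)\frac{d\ell}\ell,\qquad Z_2=\Phi'u_1u_2,\qquad Z_3=-\partial_s\big[\Phi'u_1u_2u_3\big].
\end{equation}

A bead with insertion $\alpha$ has $w=k(\theta)K_\theta$. By \eqref{eqn::K2} it has
\begin{equation}\label{eqn::u}
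u=p(\theta)\frac{\sinh(\theta\tau)}{\sinh\tau}.
\end{equation}
Applying \eqref{eqn::K2} to $\Phi'u$, the rooted generalized disk with one such bead has length density
\begin{equation}\label{eqn::onepoint}
p(\theta)\,\frac{\beta\sin(\pi\beta\theta)}\pi\,K_{\beta\theta}(L).
\end{equation}

Now weld a primal side with unrooted Laplace transform $Z$ to a rooted dual side. By \eqref{eqn::K1} and Tonelli's theorem, the total mass is
\begin{align}
&\frac{\sin\pi\beta}\pi\int_1^\infty Z\,\sinh\tau\,ds&&\text{if the dual side is unmarked},\label{eqn::glue0}\\
&p(\theta)\frac{\sin(\pi\beta\theta)}\pi\int_0^\infty Z\,\cosh(\theta\tau)\,d\tau&&\text{if the dual side has one insertion }\alpha.\label{eqn::glue1}
\end{align}

\begin{proof}[Proof of \eqref{eqn::T} and \eqref{eqn::Tj}]
Mark three points according to area in Lemma~\ref{lem::weld}(1). Restrict to the event that they lie in three different beads, on the prescribed sides. Apply Lemma~\ref{lem::reweight} to these beads and integrate $e^{-\mu A}$. On the sphere the field and the CLE are independent, so we obtain the left side of \eqref{eqn::T} or \eqref{eqn::Tj}.

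For $\LT_j$, the welded side is \eqref{eqn::glue1} with $Z=Z_2$. Substituting \eqref{eqn::u} gives \eqref{eqn::Tj}. For $\LT$, it is \eqref{eqn::glue0} with $Z=Z_3$. Integration by parts turns this into
\[\frac{\sin\pi\beta}{\pi}\int_0^\infty\Phi'u_1u_2u_3\cosh\tau\,d\tau,\]
which is \eqref{eqn::T}. The boundary term at infinity vanishes because $\sum\theta_i<1+1/\beta$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn::C}]
By Lemma~\ref{lem::sphere}(2), both sides are products of one function evaluated at $\theta_1,\theta_2,\theta_3$. By continuity it is enough to treat $\theta_2=\theta_3=\theta_0$ and $\theta_1<\theta_0$.

Let $X$ be the sum of the conformal radii at $z_1$, raised to the power $\lambda_1$, over all loops with $z_1$ on the dual side and $z_2,z_3$ on the primal side. Ignoring labels, the loops in question are $\LL_1$ and the loops nested around $z_1$ inside it. So \eqref{eqn::ssw} gives
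\begin{equation}\label{eqn::X}
\langle X\rangle=\frac{\langle\one_\LC R_1^{\lambda_1}\rangle}{1-\chi(\theta_1)}.
\end{equation}

We also compute $\langle X\rangle$ by welding. Under the weight $e^{-tA}$, scaling and Lemma~\ref{lem::forest} show that the unrooted generalized disk has length density
\[\frac{\beta\sin\pi\beta}\pi L^{-2}x^\beta K_\beta(xL),\qquad x=(t/\mu)^{1/(2\beta)}.\]
Marking a point according to area means applying $-\partial_t$. We use $(x^\nu K_\nu(x))'=-x^\nu K_{1-\nu}(x)$. One derivative at $t=\mu$, compared with \eqref{eqn::onepoint} at $\theta_0$, gives $p_0=1/(2\beta\mu)$. Two derivatives give the density $p_0^2\frac{\beta\sin\pi\beta}\pi K_\beta(L)$ for the primal side with two marked points.

We integrate this against \eqref{eqn::onepoint}. Since $\beta\theta_1+\beta<1$, identity \eqref{eqn::K3} yields
\[\langle X\rangle=\frac{p_1p_0^2\,\beta^2\sin(\pi\beta)\sin(\pi\beta\theta_1)}{2(\cos\pi\beta\theta_1+\cos\pi\beta)}.\]
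With \eqref{eqn::X} we get $\langle\one_\LC R_1^{\lambda_1}\rangle=\frac12p_1p_0^2\beta^2\sin(\pi\beta)\tan(\pi\beta\theta_1)$. This is \eqref{eqn::C}, because $\beta\theta_0=1-\beta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop::legs}}

We replace $R_i$ by $r_i$ one index at a time. By symmetry it suffices to prove
\begin{equation}\label{eqn::oneleg}
\E\big[\one_\LE R_1^{\lambda_1}W\big]=a(\theta_1)\,\E\big[\one_\LE r_1^{\lambda_1}W\big],\qquad W=\CR(V_2,z_2)^{\lambda_2}\CR(V_3,z_3)^{\lambda_3},
\end{equation}
where each $V_j$ is the domain defining either $r_j$ or $R_j$. Write $\theta=\theta_1$.

On $\LE$, the face containing $z_1$ is the exterior of a pocket $U$. It is the unique pocket that omits $z_1$, contains $z_2$ and $z_3$, and has these two points in different faces of its block. Off $\LE$ there is no such pocket. So each expectation in \eqref{eqn::oneleg} is a sum over pockets that contain $z_2,z_3$ and omit $z_1$. The remaining condition, and the domains $V_2,V_3$, are conformally invariant functions of $(U,z_2,z_3)$ and the CLE in $U$.

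Let $O$ be the component containing $z_1$ of the complement of the loop of $U$. Define
\begin{gather*}
I=\big\langle\one_\LE r_1^{\lambda_1}W\big\rangle,\\
I_{\rm dual}=\big\langle\one_{\LE\cap\{O\text{ is dual}\}}\CR(O,z_1)^{\lambda_1}W\big\rangle,\qquad
I_{\rm primal}=\big\langle\one_{\LE\cap\{O\text{ is primal}\}}\CR(O,z_1)^{\lambda_1}W\big\rangle.
\end{gather*}

We compute all three by welding. At $z_2$ and $z_3$ we apply Lemma~\ref{lem::reweight} with the domains $V_2,V_3$. This weight and the condition on the faces involve only the decorated surface $U$. In both parts of Lemma~\ref{lem::weld}, that surface is, given its length, a quantum disk with an independent CLE, independent of everything outside it. So $U$ contributes the same weighted length density $w(\ell)$ to all three quantities. We do not need to know $w$.

For $I$, we apply Lemma~\ref{lem::reweight} at $z_1$ to the exterior of $U$. Lemmas~\ref{lem::weld}(2) and~\ref{lem::disk} give
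\[I=c_1k(\theta)\,H,\qquad H=\int_0^\infty w(\ell)K_\theta(\ell)\frac{d\ell}\ell,\]
where $c_1$ depends only on $\kappa$.

For the other two, we apply Lemma~\ref{lem::reweight} at $z_1$ to the bead $O$ and use Lemma~\ref{lem::weld}(1). If $O$ is dual, then $U$ is the only marked primal bead. By \eqref{eqn::Z}, \eqref{eqn::glue1} and \eqref{eqn::K1},
\[I_{\rm dual}=p(\theta)\frac{\sin(\pi\beta\theta)}\pi\int\!\!\int e^{-\ell\cosh\tau}\cosh(\theta\tau)\,w(\ell)\frac{d\ell}\ell\,d\tau=p(\theta)\frac{\sin(\pi\beta\theta)}\pi H.\]
If $O$ is primal, then $U$ and $O$ are two marked primal beads. By \eqref{eqn::Z}, \eqref{eqn::u}, \eqref{eqn::glue0} and \eqref{eqn::K1},
\[I_{\rm primal}=p(\theta)\frac{\sin\pi\beta}\pi\int\!\!\int e^{-\ell\cosh\tau}\sinh\tau\sinh(\theta\tau)\,w(\ell)\,d\ell\,d\tau=p(\theta)\frac{\theta\sin\pi\beta}\pi H.\]
The same integral $H$ appears each time. Hence
\[I_{\rm dual}=\frac{\sin(\pi\beta\theta)}{c_1\sin(\pi\theta)}\,I,\qquad I_{\rm primal}=\frac{\theta\sin\pi\beta}{c_1\sin(\pi\theta)}\,I.\]

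At $\theta=\theta_0$ we have $I_{\rm dual}+I_{\rm primal}=I$. Also $0<I<\infty$, since two points sampled from area lie in different faces with positive probability. Therefore $1/c_1=\beta\sin(\pi\theta_0)/\sin\pi\beta$.

Finally, if $O$ is dual then $R_1=\CR(O,z_1)$. If $O$ is primal then $\LL_1$ is the outermost loop around $z_1$ in $O$. By \eqref{eqn::ssw},
\[\big\langle\one_\LE R_1^{\lambda_1}W\big\rangle=I_{\rm dual}+\chi(\theta)I_{\rm primal}=\frac{\sin(2\pi\beta\theta)-\theta\sin(2\pi\beta)}{2c_1\sin(\pi\theta)\cos(\pi\beta\theta)}\,I=a(\theta)\,I.\]
This proves \eqref{eqn::oneleg}.\qed

\section{Proof of Theorem \ref{thm::lattice}}

We write the proof for the random-cluster model. For site percolation, replace edges by sites and dual clusters by closed clusters. We use the FKG inequality, the domain Markov property, and the RSW and mixing estimates of \cite{DST}. The mixing estimate says that
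\begin{equation}\label{eqn::mixing}
\phi[A_1\cap A_2]=\big(1+O((d/d')^c)\big)\,\phi[A_1]\,\phi[A_2]
\end{equation}
if $A_1$ depends on $B(z,d)$ and $A_2$ on the complement of $B(z,d')$, with $d'\ge2d$.

For $n\ge3$ points, let $\LE$ be the event that they lie in $n$ different faces $D_1,\ldots,D_n$ of one block. This block is then unique. Put $r_i=\CR(D_i,z_i)$. On the lattice, faces are taken around the center of a plaquette at a fixed offset from the vertex closest to $z_i$. When $n=2$ we add an auxiliary third point to define $\LE$, and give it no weight. In the continuum, set
\[N_n(z;\lambda)=\E\Big[\one_\LE\prod_{i=1}^nr_i^\lambda\Big].\]

Lemma~\ref{lem::faces} shows that faces converge. Lemma~\ref{lem::small} shows that $N_n$ is dominated by very small faces as $\lambda\downarrow-\xi$. Lemma~\ref{lem::decouple} compares small faces with single vertices.

\begin{lemma}\label{lem::faces}
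Assume \textup{(C)}. As $\delta\to0$, the indicator of $\LE$ and the curves $\partial D_i$ converge jointly in law to their CLE counterparts.
\end{lemma}
\begin{proof}
The argument is close to the comparison of outer boundaries in \cite{NQSZ}. By self-duality the limiting labels are given by an independent fair coin. We couple so that the labeled loops converge almost surely.

On the lattice, a pocket is a component of the complement of the union of the closed plaquettes of a dual cluster. (For site percolation, use the triangles that have a vertex in a closed cluster.) Its boundary $\omega$ is a self-avoiding open circuit. No open path outside the pocket joins two distinct vertices of $\omega$. The exteriors of pockets are exactly the faces of blocks.

We first rule out bottlenecks of $\omega$. Suppose that $\omega$ crosses an annulus of radii $\eta<\eps$ at least four times. Consecutive crossings bound sectors that lie alternately on the two sides of $\omega$. No open path crosses an outer sector from side to side, so each outer sector contains a dual arm. We obtain six disjoint arms with pattern $(011011)$.

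This event has probability $\lesssim(\eta/\eps)^{2+c}$. For site percolation see \cite{SW}. For $q\in[1,4)$ we use the argument that gives the six-arm bound in \cite[Section~6]{DMT}. The five-arm pattern $(01101)$ has probability $\lesssim(\eta/\eps)^2$. Explore these five arms in order, starting from an interface. By the crossing estimate \cite[Theorem~1.2]{DMT}, which is uniform in boundary conditions, one more arm in the remaining region costs $(\eta/\eps)^c$. A union bound over $O(\eta^{-2})$ centers now shows that, for fixed $\eps$, bottlenecks in a bounded window have probability $O(\eta^c)$.

Fix a limiting loop and a rational point $w$ in one of its pockets. The boundaries of the lattice pockets containing $w$ are obtained from the lattice loops by deleting excursions, so they are equicontinuous. By the preceding bound, any subsequential limit in law is a Jordan curve. This curve lies in the limiting loop, and the loop does not enter the side containing $w$. So it bounds the pocket of $w$. Thus pockets converge in probability, and so does the partition of $z_1,\ldots,z_n$ into the parts of each loop.

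In the tree, $\LE$ holds exactly when two conditions hold: every loop has a part containing all but at most one of the points, and $z_1$ is on the dual side of $\LL_1$. On $\LE$, the face $D_i$ is the exterior of the smallest pocket containing all points except $z_i$. With high probability, these conditions and domains depend on finitely many macroscopic loops. The lemma follows.
\end{proof}

\begin{lemma}\label{lem::small}
Assume \textup{(C)}. Then $N_n(z;\lambda)<\infty$ for $\lambda>-\xi$. As $\lambda\downarrow-\xi$ we have $N_n(z;\lambda)\asymp N_2(0,1;\lambda)^{n/2}\to\infty$. Moreover, for each $\eps>0$, restricting the expectation to $\{D_i\subset B(z_i,\eps)\text{ for all }i\le n\}$ changes it by a factor tending to one.
\end{lemma}
\begin{proof}
We first compute $N_2$. Since $\theta_0=1/\beta-1$,
\[\frac{\sinh(\theta_0\tau)}{\sinh\tau\sinh(\tau/\beta)}=\coth\tau-\coth\frac\tau\beta,\qquad\frac{\cosh(\theta_0\tau)}{\sinh\tau\sinh(\tau/\beta)}=\coth\tau\coth\frac\tau\beta-1.\]
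So at $\boldsymbol\theta=(\theta,\theta,\theta_0)$ the integrals are elementary:
\[J+J_3=\int_0^\infty\frac{\sinh^2(\theta\tau)}{\sinh^2\tau}d\tau=\frac{1-\pi\theta\cot\pi\theta}2,\qquad J_1=J_2=\frac\pi4\big(\beta\cot\pi\beta\theta-\cot\pi\theta\big).\]
As $\sin(2\pi\beta\theta_0)=-\sin2\pi\beta$, we obtain
\begin{equation}\label{eqn::Bdiag}
\LB(\theta,\theta,\theta_0)=\frac\pi2F(\theta)\cot\pi\theta-\frac12F'(\theta)=\frac{F(\theta)^2}{2\sin\pi\theta}\Big(\frac{\sin\pi\theta}{F(\theta)}\Big)'.
\end{equation}

On $(0,1/\beta)$, the only zero of $\LY(\theta,\theta,\theta_0)$ is a simple one at $\theta=1$. By \eqref{eqn::product}, $N_2(0,1;\lambda(\theta))$ is therefore a nonvanishing analytic function times $(\sin\pi\theta/F(\theta))'$. Its first singularity is a pole at $\theta_*$. It is the Laplace transform of a positive measure, so by Landau's theorem it is finite for $\lambda>-\xi$ and diverges as $\lambda\downarrow-\xi$.

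Next, choose a sequence $\delta\to0$ along which, for every $j\ge1$, the probability of two disjoint open arms from radius $2^{-j}$ to radius $1$ converges. Call the limit $b_j$, and let $S(\lambda)=\sum_jb_j2^{-j\lambda}$. By RSW, $b_{j+1}\asymp b_j$. We claim that
\begin{equation}\label{eqn::apriori}
\PP\big[\LE,\ r_i\le2^{-j_i}\text{ for }i\le n\big]\asymp\prod_{i\le n}b_{j_i}.
\end{equation}
By Lemma~\ref{lem::faces} it suffices to argue on the lattice.

For the upper bound, the block separates three fixed points, so its diameter is bounded below. It comes within distance $r_i$ of $z_i$, and any two of its vertices lie on a common circuit. This gives two disjoint arms around each $z_i$, and we apply \eqref{eqn::mixing}.

For the lower bound, ask for these arms, for an open circuit at both ends of each annulus, and for two disjoint open paths linking the annuli of consecutive points. By Menger's theorem all the circuits then lie in one block. FKG and RSW give \eqref{eqn::apriori}.

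If also $D_1\not\subset B(z_1,\eps)$, the dual cluster along $\partial D_1$ provides a dual arm from radius $2^{-j_1}$ to radius $\eps/2$. By FKG and RSW, the upper bound in \eqref{eqn::apriori} gains a factor $C_\eps2^{-cj_1}$.

Summing over scales, for $\lambda$ near $-\xi$ we get $N_n(z;\lambda)\asymp S(\lambda)^n$. The contribution of large faces is at most $C_\eps S(\lambda+c)S(\lambda)^{n-1}$. The case $n=2$ shows that $S$ is finite on $(-\xi,\infty)$ and diverges at $-\xi$. All the assertions follow.
\end{proof}

For a nonnegative function $f$ on closed curves, let $M_n^\delta(z;f)$ be the lattice expectation of $\one_\LE\prod_{i\le n}f(\partial D_i-z_i)$. Here $z_i$ is identified with its closest vertex.

\begin{lemma}\label{lem::decouple}
Fix $z_1,\ldots,z_n$ and $\eta>0$. There is $\eps>0$ with the following property. If $\delta$ is small, $f$ vanishes on curves not contained in $B(0,\eps)$, and $M_2^\delta(0,1;f)>0$, then
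\[\bigg|\log\frac{P_n^\delta(z)}{P_2^\delta(0,1)^{n/2}}-\log\frac{M_n^\delta(z;f)}{M_2^\delta(0,1;f)^{n/2}}\bigg|\le\eta.\]
\end{lemma}
\begin{proof}
Take $\eps\ll d\ll1$. Let $\omega_i$ be either the vertex $z_i$ or a circuit around it in $B(z_i,\eps)$. Let $A(\omega_i)$ be the event that $\omega_i$ is open and joined to $\partial B(z_i,d)$ by two disjoint open paths. The paths may share their starting point if $\omega_i$ is a vertex. Define
\[v(\omega_1,\ldots,\omega_n)=\phi\Big[\omega_1,\ldots,\omega_n\text{ lie in one block}\ \Big|\ \bigcap_iA(\omega_i)\Big].\]
The gluing used for \eqref{eqn::apriori} gives $v\ge c(d)>0$. We claim that any two values of $v$ differ by $O((\eps/d)^c)$.

We couple three configurations: an unconditioned one and the two conditioned ones. We reveal their edges one at a time, using the same uniform variable for all three. Both conditioning events are increasing. By FKG, the unconditioned configuration stays below the other two at every step.

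Reveal first the disks $B(z_i,\eps)$. Then explore outward from each disk to the innermost circuit $\Gamma_i$ around it that is open in the unconditioned configuration, and reveal everything inside $\Gamma_i$. By RSW, with probability $1-O((\eps/d)^c)$ each $\Gamma_i$ lies in $B(z_i,d)$. It is open in all three configurations.

By Menger's theorem, $A(\omega_i)$ is then the intersection of $A(\Gamma_i)$ with an event inside $\Gamma_i$. Given these events, the $\omega_i$ share a block if and only if the $\Gamma_i$ do. By the domain Markov property, this has conditional probability $v(\Gamma_1,\ldots,\Gamma_n)$ in both conditioned configurations. The claim follows.

Let $v_0$ be the value of $v$ for single vertices. Below, $o(1)$ tends to zero uniformly in $\delta$ and $f$ as $\eps\to0$ and then $d\to0$. By \eqref{eqn::mixing} and translation invariance,
\[P_n^\delta(z)=(1+o(1))\,v_0\,\phi[A(\{0\})]^n.\]

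A circuit $\omega_i$ bounds a face of its block when no open path inside it joins two of its vertices. Call this event $A'(\omega_i)$. Given that $\omega_i$ is open, it is independent of the configuration outside $\omega_i$. Summing over the possible boundaries of the faces gives
\[M_n^\delta(z;f)=(1+o(1))\,v_0\Big(\sum_\omega f(\omega)\,\phi[A(\omega)\cap A'(\omega)]\Big)^n.\]
The same two formulas hold for the pair $(0,1)$. The local factors cancel in the ratios.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::lattice}]
Fix $\eta>0$ and take $\eps$ from Lemma~\ref{lem::decouple}. For $\lambda>-\xi$, choose bounded continuous functions $f$ increasing to
\[\partial D\mapsto\CR(D,0)^\lambda\,\one\{\overline D\subset B(0,\eps)\}.\]
Let $\delta\to0$ using Lemma~\ref{lem::faces}. Then let $f$ increase, and finally let $\lambda\downarrow-\xi$ using Lemma~\ref{lem::small}.

It follows that any subsequential limit of $P_n^\delta(z)/P_2^\delta(0,1)^{n/2}$ is within a factor $e^{\eta}$ of any subsequential limit of $N_n(z;\lambda)/N_2(0,1;\lambda)^{n/2}$. Since $\eta$ is arbitrary, both ratios converge, and
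\[G_n(z)=\lim_{\lambda\downarrow-\xi}\frac{N_n(z;\lambda)}{N_2(0,1;\lambda)^{n/2}}\in(0,\infty).\]
A M\"obius map $\psi$ preserves the law of the CLE and multiplies $r_i$ by $|\psi'(z_i)|$. This proves the covariance, which fixes the form of $G_2$ and $G_3$.

It remains to compute $\mathsf C$. Take three points at mutual distance one and let $\lambda=\lambda(\theta)$. In \eqref{eqn::product}, the factors $g/F$ cancel from the combination
\[\frac{N_3(z;\lambda)^2\,\PP[\LE]}{N_2(0,1;\lambda)^3}=\frac{(\LY\LB)(\theta,\theta,\theta)^2\,(\LY\LB)(\theta_0,\theta_0,\theta_0)}{(\LY\LB)(\theta,\theta,\theta_0)^3}.\]
This holds for $\theta\le\theta_0$. By Lemma~\ref{lem::small} and analyticity, it holds for all $\theta<\theta_*$. Letting $\theta\uparrow\theta_*$ and substituting \eqref{eqn::probE} gives \eqref{eqn::constant}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ACSW1} M.~Ang, G.~Cai, X.~Sun, B.~Wu. Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond. arXiv:2107.01788.
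\bibitem{ACSW2} M.~Ang, G.~Cai, X.~Sun, B.~Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.
\bibitem{AG} M.~Ang, E.~Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{AHS1} M.~Ang, N.~Holden, X.~Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{AHS2} M.~Ang, N.~Holden, X.~Sun. The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{ARS} M.~Ang, G.~Remy, X.~Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.
\bibitem{BN} V.~Beffara, P.~Nolin. On monochromatic arm exponents for 2D critical percolation. \emph{Ann. Probab.} 39 (2011).
\bibitem{Cai} G.~Cai. Monochromatic arm exponents for critical planar percolation. arXiv:2611.05101.
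\bibitem{Camia} F.~Camia. Conformal covariance of connection probabilities and fields in 2D critical percolation. \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{CN} F.~Camia, C.~M.~Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268 (2006).
\bibitem{DV} G.~Delfino, J.~Viti. On three-point connectivity in two-dimensional percolation. \emph{J. Phys. A} 44 (2011).
\bibitem{DMT} H.~Duminil-Copin, I.~Manolescu, V.~Tassion. Planar random-cluster model: fractal properties of the critical phase. \emph{Probab. Theory Related Fields} 181 (2021).
\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349 (2017).
\bibitem{GPS} C.~Garban, G.~Pete, O.~Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26 (2013).
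\bibitem{GMQ} E.~Gwynne, J.~Miller, W.~Qian. Conformal invariance of $\CLE_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.} (2021).
\bibitem{KS} A.~Kemppainen, S.~Smirnov. Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE. arXiv:1609.08527.
\bibitem{KRV} A.~Kupiainen, R.~Rhodes, V.~Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191 (2020).
\bibitem{LDJS} M.~Li, Y.~Deng, J.~L.~Jacobsen, J.~Salas. Backbone three-point correlation function in the two-dimensional Potts model. Preprint.
\bibitem{IG4} J.~Miller, S.~Sheffield. Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees. \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{MSW} J.~Miller, S.~Sheffield, W.~Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181 (2021).
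\bibitem{MW} J.~Miller, W.~Werner. On the direct SLE-martingale approach to the integrability of conformal loop ensembles. arXiv:2610.31648.
\bibitem{NQSZ} P.~Nolin, W.~Qian, X.~Sun, Z.~Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.
\bibitem{OAI} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, October 2026, github.com/openai/math.
\bibitem{SSW} O.~Schramm, S.~Sheffield, D.~B.~Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{SW} S.~Smirnov, W.~Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8 (2001).
\bibitem{Tutte} W.~T.~Tutte. A census of planar maps. \emph{Canad. J. Math.} 15 (1963).
\bibitem{Wu} H.~Wu. Polychromatic arm exponents for the critical planar FK-Ising model. \emph{J. Stat. Phys.} 170 (2018).
\end{thebibliography}

\end{document}
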